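\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Pio}{\mathring{\Pi}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\M{{\mathcal M}}
\def\Gr{{\rm Gr}}
\def\GL{{\rm GL}}
\def\Fl{{\rm Fl}}
\def\Id{{\rm Id}}
\def\Jac{{\rm Jac}}
\def\dlog{{\rm dlog}\,}
\newcommand{\defn}[1]{{\bf #1}}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{proposition}{section}

\begin{document}
\title{Dimers, positroids, and the number of tiles of the amplituhedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the positroid cells in an arbitrary tiling of the $m=4$ amplituhedron. If every cell is counted with its degree, the total is always a Narayana number, namely the number of Temperley-Lieb immanants of $\Gr(k,n-4)$. For tilings by cells of degree one, this proves the $m=4$ case of the magic number conjecture of Karp, Williams and Zhang. For all tilings it gives the conjectured number as an upper bound.

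The proof attaches to each cell a linear functional on the degree four component of the homogeneous coordinate ring of the Grassmannian. These functionals are additive over tilings, and their limiting value on a product of two explicit quadrics is the degree of the tile.
\end{abstract}
\maketitle

\section{Introduction}

Let $k\geq 1$, let $m$ be a positive even integer, and let $n\geq k+m$. Call a real $(k+m)\times n$ matrix $Z$ \defn{positive} if its maximal minors are positive. The \defn{amplituhedron} $\mathcal A(Z)$ of Arkani-Hamed and Trnka \cite{AT} is the image of the map
$$
\Gr(k,n)_{\geq 0}\longrightarrow \Gr(k,k+m),\qquad C\longmapsto CZ^T .
$$
We study the ways of cutting $\mathcal A(Z)$ into images of positroid cells, that is, of the families of points obtained from the dimer model on planar bipartite graphs. The case $m=4$ is the one that computes scattering amplitudes.

\subsection{Tiles and tilings}

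For a positroid $\M$ of rank $k$ on $[n]$, write $\Pi_\M$ for the positroid variety, $\Pio_\M$ for its open stratum, and $(\Pi_\M)_{>0}$ for the positroid cell. Let $Z(\M)\subset \mathcal A(Z)$ be the image of the cell.

We call $\M$ a \defn{tile} if $\dim \Pi_\M=km$ and $C\mapsto CZ^T$ is injective on $(\Pi_\M)_{>0}$ for every positive $Z$. A \defn{tiling} is a set $\tau$ of tiles such that, for every positive $Z$, the sets $Z(\M)$ with $\M\in\tau$ are disjoint and have dense union in $\mathcal A(Z)$. These are the ``all-$Z$'' tilings of \cite{PSTW}. We do not assume that tiles meet face to face.

The \defn{degree} $\deg(\M)$ of a tile, also called its intersection number, is the degree of the rational map $\Pi_\M\dashrightarrow \Gr(k,k+m)$ for generic $Z$; see \cite{ABCGPT,LamAmp}. It is a positive integer.

\subsection{Immanants and magic numbers}

Using double and triple dimers, Lam \cite{Lam} constructed bases of the degree two and degree three components of the homogeneous coordinate ring of the Grassmannian: the Temperley-Lieb immanants and the web immanants. The dimensions of these components also appear in a conjecture about tilings.

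Karp, Williams and Zhang \cite{KWZ} predicted that $\mathcal A(Z)$ has a decomposition whose number of pieces is the number of plane partitions in a $k\times(n-k-m)\times (m/2)$ box. This is the dimension of the degree $m/2$ component of $\C[\Gr(k,n-m)]$. The assertion that \emph{every} tiling has this size is the \defn{magic number conjecture} \cite{PSTW}. So tiles should be equinumerous with Temperley-Lieb immanants when $m=4$, and with web immanants when $m=6$.

The conjecture holds for $k=1$, where $\mathcal A(Z)$ is a cyclic polytope (see \cite{OT}), and parity duality \cite{GL} exchanges $k$ with $n-k-m$. The case $m=2$ is a theorem of Parisi, Sherman-Bennett, Tessler and Williams \cite{PSTW}. For $m=4$ and general $k$ and $n$, the count was known, as far as we are aware, only for explicitly constructed tilings such as those from the BCFW recursion \cite{ELT,ELPSTW,Gal}.

\subsection{The number of tiles}

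Our main result is the following.

\begin{theorem}\label{thm:main}
Let $m=4$. Every tiling $\tau$ satisfies
$$
\sum_{\M\in\tau}\deg(\M)=\frac1{k+1}\binom{n-4}{k}\binom{n-3}{k}.
$$
Hence the number of tiles is at most the number of Temperley-Lieb immanants of $\Gr(k,n-4)$, with equality if and only if all the tiles have degree one.
\end{theorem}

We deduce it from the fact that the degree is a valuation on tiles.

\begin{theorem}\label{thm:valuation}
Let $m=4$, and let $a_\M$ be integers indexed by tiles. Suppose that for every positive $Z$ the function $\sum_\M a_\M\mathbf 1_{Z(\M)}$ vanishes almost everywhere. Then $\sum_\M a_\M\deg(\M)=0$.
\end{theorem}

We do not know whether an $m=4$ tiling can contain a tile of degree greater than one. By Theorem \ref{thm:main}, such a tile is the only way the conjecture could fail for $m=4$. We do not prove the conjecture for $m\geq6$; see Remark \ref{rem:six}.

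\subsection{Quadrics and quartics}

Summing residues over the points of $\Pi_\M$ orthogonal to an $m\times n$ matrix $z$ gives a linear functional $L^z_\M$ on the degree $m$ component of $\C[\Gr(k,n)]$. In Section \ref{sec:residues} we show that these functionals add up over tilings. In Section \ref{sec:triangles} we exhibit, for $m=2$, a quadric $\kappa$ on which every one of them takes the value $1$.

In Section \ref{sec:splitting} we take $m=4$ and use the torus action to pull the first two rows of $z$ away from the last two. Each point of $\Pi_\M$ orthogonal to $z$ then breaks into two solutions of $m=2$ problems, and contributes $\pm1$ to the value of $L^z_\M$ on a product of two quadrics. The key step is that for a tile all these signs are $+1$ (Lemma \ref{lem:sign}).

Several ingredients come from earlier work. The functional $L^z_\M$ is the Grassmannian contour integral of \cite{ABCGPT}. The relation between real chains and logarithmic forms is the subject of \cite{ABL,BD}. The cells of Section \ref{sec:triangles} are the $m=2$ tiles of \cite{LPSV,PSW}. The quadratic form behind $\kappa$ is the one that computes the Maslov index \cite{Tho}. Temperley-Lieb immanants have been applied to amplituhedra in other ways in \cite{LamCDM,Gal,KT}.

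\section{Positroid cells and residues}\label{sec:residues}

\subsection{Positive charts}

Put $\Omega=\dlog t_1\wedge\cdots\wedge\dlog t_d$ on $(\C^*)^d$, and orient $\R_{>0}^d$ by $\Omega$. The push-forward of a form under a generically finite map means its trace.

\begin{lemma}\label{lem:hodge}
Let $X$ be a $d$-dimensional irreducible variety defined over $\R$, and let $\phi_j:(\C^*)^d\dashrightarrow X$ be finitely many dominant rational maps defined over $\R$. Let $U\subset X$ be a smooth dense open set, defined over $\R$, such that each $V_j:=\phi_j^{-1}(U)\to U$ is finite and \'etale. If $a_j$ are integers with
$$
\sum_j a_j\,(\phi_j)_*[V_j\cap\R_{>0}^d]=0
$$
as a combination of oriented components of $U(\R)$, then $\sum_j a_j(\phi_j)_*\Omega=0$.
\end{lemma}

\begin{proof}
The orthant is a closed submanifold of $(\C^*)^d$ meeting the compact torus transversally in one point. Since $H^d((\C^*)^d)$ is one-dimensional, the Borel--Moore class of the orthant is Poincar\'e dual to $\pm(2\pi i)^{-d}[\Omega]$. Duality commutes with restriction to $V_j$ and with push-forward along a finite covering. Therefore $\eta=\sum_j a_j(\phi_j)_*\Omega$ is exact on $U(\C)$.

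Pass to a connected finite \'etale cover of $U$ over which every $V_j$ splits. There $\eta$ becomes an integer combination of forms $\dlog u_1\wedge\cdots\wedge\dlog u_d$, where the $u_i$ are units. So it has logarithmic poles on a normal crossings compactification. By Deligne's theorem \cite[\S3.2]{Del}, an exact global logarithmic form is zero.
\end{proof}

Let $X_{>0}$ be a manifold of smooth real points of $X$. A \defn{positive chart} is a birational map $\phi:(\C^*)^d\dashrightarrow X$, defined over $\R$, that restricts to a diffeomorphism $\R^d_{>0}\to X_{>0}$. Applying Lemma \ref{lem:hodge} to two charts gives the following.

\begin{corollary}\label{cor:form}
The form $\phi_*\Omega$ depends only on $X_{>0}$ and its orientation, and it changes sign with the orientation.
\end{corollary}

Every positroid $\M$ is represented by a reduced planar bipartite graph in the disk. The boundary measurements of such a graph give an open embedding of the torus of edge weights modulo gauge into $\Pio_\M$, and this is a positive chart for $(\Pi_\M)_{>0}$ \cite{Pos,MS}. In particular
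\begin{equation}\label{eq:dim}
\dim\Pi_\M=\#\{\text{edges}\}-\#\{\text{interior vertices}\}.
\end{equation}
We refer to the image of the embedding as \defn{the chart} of $\M$. An orientation of the cell determines a form $\omega_\M$, which is regular and nowhere zero on the chart.

\subsection{Residue functionals}\label{ssec:functionals}

For an $m\times n$ matrix $z$ of rank $m$, let $z^\perp=\{C\in\Gr(k,n)\mid Cz^T=0\}$. This is a translate of $\Gr(k,n-m)$ and has codimension $km$. By Kleiman's theorem \cite{Kle}, for generic $z$ it misses any given subvariety of dimension less than $km$. It also meets a given irreducible subvariety of dimension $km$ transversally, and only inside a given dense open subset.

Let $\M$ be oriented and of dimension $km$, and let $I\in\M$. If $\Delta_I(C)\neq0$, write $C^I$ for the matrix representing $C$ that has the identity in columns $I$. For any $m\times n$ matrix $y$, define $\Jac^I_\M(C,y)$ by
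$$
\bigwedge_{r=1}^k\bigwedge_{\alpha=1}^m d(C^Iy^T)_{r\alpha}=\Jac^I_\M(C,y)\,\omega_\M .
$$
This depends only on the columns of $y$ outside $I$.

Let $P$ be a form of degree $m$ in the Pl\"ucker coordinates. For generic $z$, set
$$
L^z_\M(P):=\sum_{C\in\Pi_\M\cap z^\perp}\frac{P(C^I)}{\Jac^I_\M(C,z)},
$$
choosing for each $C$ some $I$ with $\Delta_I(C)\ne0$. The choice does not matter: at a point where $Cz^T=0$, replacing the representing matrix $C$ by $gC$ multiplies both numerator and denominator by $\det(g)^m$.

\begin{lemma}\label{lem:trace}
Let $Z=\binom{\zeta}{z}$ be generic, where $\zeta$ has $k$ rows and $z$ has $m$ rows. The fiber of $\Pi_\M\dashrightarrow\Gr(k,k+m)$ over the origin of the affine space $\{(\Id\,|\,X)\}$ is $\Pi_\M\cap z^\perp$, and the degree of the map is $\#(\Pi_\M\cap z^\perp)$. At the origin, the push-forward of $\omega_\M$ equals
$$
L^z_\M\bigl(\det(C\zeta^T)^m\bigr)\,\bigwedge_{r,\alpha}dX_{r\alpha}.
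$$
\end{lemma}

\begin{proof}
Any point of the closure of the graph that lies over the origin satisfies $Cz^T=0$. There are finitely many such $C$, and $\det(C\zeta^T)\neq0$ at each of them because $\zeta$ is generic. Near these points the map is $X=(C\zeta^T)^{-1}Cz^T$. Its Jacobian there is $\det(C^I\zeta^T)^{-m}\Jac^I_\M(C,z)$, which is nonzero by transversality. So the map is finite and \'etale over a neighborhood of the origin, and the claims follow.
\end{proof}

\subsection{Orienting the tiles}

Let $E_I$ be the $k\times n$ matrix whose rows are the unit vectors $e_i$, $i\in I$, in increasing order. Call a real $m\times n$ matrix $y$ \defn{$I$-positive} if
\begin{enumerate}
\item its columns indexed by $I$ are zero, and
\item after column $j$ is multiplied by $(-1)^{\#\{i\in I\,\mid\, i>j\}}$ for each $j$, the other columns form a matrix with positive maximal minors.
\end{enumerate}
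The signs are chosen so that $Z_{I,y}:=\binom{E_I}{y}$ has nonnegative maximal minors. In particular $Z_{I,y}$ is a limit of positive matrices.

An oriented positroid of dimension $km$ is \defn{coherent} if $\Jac^I_\M(C,y)\geq0$ for all $I\in\M$, all $C\in(\Pi_\M)_{>0}$ and all $I$-positive $y$.

The Grassmannian of oriented $k$-planes in $\R^{k+m}$ has a $\GL^+_{k+m}$-invariant orientation that is given by $\bigwedge dX_{r\alpha}$ on $\{(\Id\,|\,X)\}$. We lift $C\mapsto CZ^T$ to this double cover by representing $C$ by a matrix with nonnegative maximal minors.

\begin{lemma}\label{lem:tile}
Every tile has an orientation for which the lifted map has nonnegative Jacobian for all positive $Z$. With this orientation the tile is coherent. Its degree is at least one.
\end{lemma}

\begin{proof}
The lifted map is an injective map between manifolds of the same dimension, so it has local degree $\pm1$ at every point. This sign is locally constant in $(C,Z)$, and both the cell and the set of positive matrices are connected. Orient the cell so that the sign is $+1$. The Jacobian is then nonnegative.

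For $Z=Z_{I,y}$ the map is $C\mapsto(\Id\,|\,C^Iy^T)$, so coherence follows by continuity in $Z$. Finally, the Jacobian of an injective smooth map cannot vanish identically. Hence the rational map is dominant for every positive $Z$, and such $Z$ are Zariski dense.
\end{proof}

From now on tiles carry this orientation.

\subsection{Additivity}

\begin{proposition}\label{prop:additive}
Let $a_\M$ be integers indexed by tiles, such that $\sum a_\M\mathbf 1_{Z(\M)}$ vanishes almost everywhere for every positive $Z$. Then $\sum a_\M L^z_\M=0$ for generic $z$.
\end{proposition}

\begin{proof}
Fix a positive $Z$ with columns $Z_1,\ldots,Z_n$, and compose the charts of the tiles with $C\mapsto CZ^T$. Choose $U\subset\Gr(k,k+m)$ as in Lemma \ref{lem:hodge}, small enough that $h(Y)=\det(Y^T|Z_1|\cdots|Z_m)$ has no zero on $U$. If $C$ has nonnegative maximal minors, then
$$
h(CZ^T)=\sum_I\Delta_I(C)\det(Z_I|Z_1|\cdots|Z_m)\geq0 .
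$$
So over $U(\R)$ all tiles lift to the sheet $h>0$ of the double cover. We use this sheet to orient $U(\R)$.

Each tile is injective and preserves orientation. Its chain is therefore the sum of those components of $U(\R)$ that lie in $Z(\M)$, and it meets no other component. By hypothesis the weighted sum of these chains is zero. By Lemma \ref{lem:hodge}, so is the weighted sum of the push-forwards of the forms $\omega_\M$.

Positive matrices are Zariski dense. Thus Lemma \ref{lem:trace} shows that for generic $z$ the functional $\sum a_\M L^z_\M$ kills $\det(C\zeta^T)^m$ for all $\zeta$. These polynomials span a nonzero $\GL_n$-submodule of the degree $m$ component of $\C[\Gr(k,n)]$. That component is irreducible, so they span all of it.
\end{proof}

\section{Triangles and quadrics}\label{sec:triangles}

In this section $m=2$. We write $z_1,\ldots,z_n$ for the columns of a $2\times n$ matrix $z$, and $\langle ij\rangle=\det(z_i|z_j)$.

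\subsection{Triangle positroids}

Call $\M$ a \defn{triangle positroid} if $\dim\Pi_\M=2k$ and $\Pi_\M$ meets $z^\perp$ for generic $z$.

\begin{lemma}\label{lem:triangles}
Let $\M$ be a triangle positroid. There are triples $T_r=\{a_r<b_r<c_r\}$, for $r=1,\ldots,k$, with the following properties.
\begin{enumerate}
\item Of any two of the triples, one lies in an interval $[i,j]$ such that the other has no element strictly between $i$ and $j$.
\item The chart of $\M$ consists of the row spans of the matrices $C$ whose $r$-th row has support $T_r$. Up to signs, its coordinates are $x_r=C_{r,c_r}/C_{r,b_r}$ and $x'_r=C_{r,a_r}/C_{r,b_r}$.
\item Each point of $(\Pi_\M)_{>0}$ is represented by such a matrix with nonnegative maximal minors.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a reduced graph for $\M$, with the color conventions of \cite{Lam}. By inserting and contracting bivalent vertices, arrange that each boundary vertex $i$ is joined to a black interior vertex $\beta_i$, and that each white interior vertex has degree three, unless it comes from a lollipop. A dimer configuration has $i$ in its boundary subset exactly when it does not use the boundary edge at $i$.

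Suppose that there is a white lollipop at $i$, or that $\beta_i=\beta_j$ for some $i\ne j$. Then every element of $\M$ meets a fixed set of size at most two. Hence every $C\in\Pi_\M$ contains a nonzero vector supported on that set, and so is not orthogonal to a generic $z$. This is a contradiction.

So the $\beta_i$ are distinct and all white interior vertices are trivalent. Let $p$ be the number of white interior vertices, and let $q$ be the number of black interior vertices other than the $\beta_i$. Counting the edges of a dimer configuration gives $k=p-q$. By \eqref{eq:dim},
$$
2k=(n+3p)-(n+p+q)=2k+q .
$$
Thus $q=0$ and $p=k$. Let $T_r$ record the neighbors of the $r$-th white vertex.

By planarity, any $T_s$ with $s\neq r$ lies in one of the three closed arcs into which $T_r$ divides the circle. This gives (1). By Kasteleyn's theorem for graphs with boundary \cite{Spe}, the boundary measurements are the maximal minors of the $k\times n$ matrix of edge weights, once suitable signs are attached to the edges. This gives (2) and (3).
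\end{proof}

We orient every triangle positroid by $\omega_\M=\bigwedge_r(\dlog x_r\wedge\dlog x'_r)$.

\subsection{The quadric $\kappa$}

Define a symmetric bilinear form on $\C^n$ by
$$
B_z(\xi,\eta)=\frac12\sum_{i<j}(\xi_i\eta_j+\eta_i\xi_j)\langle ij\rangle .
$$
For a $k\times n$ matrix $C$, let $\kappa(C,z)$ be the determinant of the Gram matrix of $B_z$ on the rows of $C$. By the Cauchy--Binet formula, $\kappa(\,\cdot\,,z)$ is a quadratic form in the Pl\"ucker coordinates.

\begin{proposition}\label{prop:kappa}
Let $\M$ be a triangle positroid.
\begin{enumerate}
\item For generic $z$, the intersection $\Pi_\M\cap z^\perp$ is one point.
\item If $C$ is in the chart, $\Delta_I(C)\neq0$ and $Cz^T=0$, then $\Jac^I_\M(C,z)=\kappa(C^I,z)$.
\item $\M$ is coherent.
\end{enumerate}
\end{proposition}

\begin{proof}
For generic $z$ the intersection lies in the chart. There the $r$-th row must be the linear relation among $z_{a_r},z_{b_r},z_{c_r}$. This proves (1).

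For (2), both sides are multiplied by $\det(g)^2$ when the representing matrix is multiplied by $g$. So we may compute with the matrix of Lemma \ref{lem:triangles}. Let $\xi$ be its $r$-th row, with support $a<b<c$. The relation $\xi_az_a+\xi_bz_b+\xi_cz_c=0$ gives
$$
D_r:=\xi_a\xi_b\langle ab\rangle=\xi_b\xi_c\langle bc\rangle=\xi_c\xi_a\langle ca\rangle .
$$
Holding $\xi_b$ fixed, we have $d(\xi z^T)=\xi_cz_c\,\dlog x_r+\xi_az_a\,\dlog x'_r$. The wedge of its two components is $D_r\,\dlog x_r\wedge\dlog x'_r$. So the Jacobian is $\prod_rD_r$.

On the other hand, $B_z(\xi,\xi)=D_r+D_r-D_r=D_r$. Now take two different rows $\xi,\eta$, with $\eta$ supported in $[i,j]$ and $\xi$ vanishing strictly between $i$ and $j$. The coefficient of $\xi_p$ in $2B_z(\xi,\eta)$ is
$$
\sum_{q>p}\eta_q\langle pq\rangle-\sum_{q<p}\eta_q\langle pq\rangle .
$$
For $p\leq i$ or $p\geq j$ this equals $\pm\sum_q\eta_q\langle pq\rangle$, which is zero. So the Gram matrix is diagonal, and $\kappa=\prod_rD_r$.

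For (3), let $C\in(\Pi_\M)_{>0}$ and let $y$ be $I$-positive. Put $X=C^Iy^T$, $z=y-X^TE_I$ and $Z=Z_{I,y}$. Then $Cz^T=0$, and $z$ agrees with $y$ outside $I$. By (2) it suffices to show that each $D_r$ is nonnegative. Column operations and the Cauchy--Binet formula give
$$
\langle ab\rangle=\det\bigl(Z(C^I)^T\,|\,Z_a\,|\,Z_b\bigr)=\sum_S\Delta_S(C^I)\det(Z_S|Z_a|Z_b).
$$
In a nonzero term, $S$ avoids $a$ and $b$. It must then contain $c$, since the row $\xi$ cannot vanish on $S$. Write $S=K\cup\{c\}$, and let $\nu$ be the number of elements of $K$ between $a$ and $b$.

The determinant $\det(Z_S|Z_a|Z_b)$ has sign $(-1)^\nu$. Expanding along the row $\xi$ shows that the minors $\Delta_{K\cup\{a\}}$ and $\Delta_{K\cup\{b\}}$ are nonzero, with ratio $(-1)^\nu\xi_a/\xi_b$. This ratio is positive, so $\xi_a\xi_b$ also has sign $(-1)^\nu$. Thus every term of $D_r=\xi_a\xi_b\langle ab\rangle$ is nonnegative.
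\end{proof}

\begin{remark}
An $m=2$ tile is a triangle positroid, and its two orientations agree since both are coherent. So $L^z_\M(\kappa(\,\cdot\,,z))=1$. By Proposition \ref{prop:additive}, all $m=2$ tilings have the same size. This is another proof of the theorem of \cite{PSTW}.
\end{remark}

\section{Splitting a cell in two}\label{sec:splitting}

In this section $m=4$.

\subsection{Richardson varieties}

Let $\Fl$ be the variety of complete flags in $\C^n$, with $\GL_n$ acting on the right. Let $\pi:\Fl\to\Gr(k,n)$ be the projection, and put $D_t={\rm diag}(t,t^2,\ldots,t^n)$. We identify a permutation $v$ with its coordinate flag. The Schubert cell and the opposite Schubert cell of $v$ are
$$
X_v=\{F\mid \lim_{t\to\infty}FD_t=v\},\qquad X^v=\{F\mid \lim_{t\to0}FD_t=v\}.
$$
For $u\leq w$ in Bruhat order, the open Richardson variety $R_{u,w}=X^u\cap X_w$ is smooth and irreducible of dimension $\ell(w)-\ell(u)$. Its closure is the union of the $R_{u',w'}$ with $u\leq u'\leq w'\leq w$. Its totally nonnegative part $R^{>0}_{u,w}$ is a connected component of its real locus \cite{Rie}.

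Let $U_v$ be the translate of the big cell that is centered at $v$. It contains $X_v$ and $X^v$. We use the following known results.

\begin{enumerate}
\item[(R1)] If $\pi(R_{u,w})$ has dimension $\ell(w)-\ell(u)$, then $\pi$ maps $R_{u,w}$ isomorphically onto an open positroid variety. Every open positroid variety arises in this way \cite{KLS,KLS2}. The image of $R^{>0}_{u,w}$ is then a component of the real locus contained in the positroid cell, so it equals that cell.
\item[(R2)] There is a group $N_v$ of lower unitriangular matrices such that $(E,g)\mapsto Eg$ is an isomorphism $X^v\times N_v\to U_v$ \cite{KL}.
\item[(R3)] There is a torus-equivariant isomorphism $X_v\times X^v\to U_v$, defined over $\R$ and written $(F',F'')\mapsto F'*F''$, with $F'*v=F'$ and $v*F''=F''$. For $u\leq v\leq w$ it identifies $R_{u,v}\times R_{v,w}$ with $R_{u,w}\cap U_v$ \cite{KWY}. It also identifies $R^{>0}_{u,v}\times R^{>0}_{v,w}$ with $R^{>0}_{u,w}$ \cite{BH}; see also \cite{GKL}.
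\end{enumerate}

\subsection{Gluing}

Fix an oriented positroid $\M$ of dimension $4k$, and use (R1) to identify $\Pio_\M$ with some $R_{u,w}$. A \defn{splitting} of $\M$ is a permutation $v\in[u,w]$ such that $\pi$ identifies $R_{u,v}$ and $R_{v,w}$ with the open varieties of two triangle positroids $\M'$ and $\M''$. For example, when $k=1$ the cell with support $i_0<\cdots<i_4$ splits into the triangles $\{i_0,i_1,i_2\}$ and $\{i_2,i_3,i_4\}$.

Fix a splitting $v$. Put $I=\{v(1),\ldots,v(k)\}$ and $\sigma=\sum_{i\in I}i$, and note that $\Delta_I$ has no zero on $\pi(U_v)$. For $t>0$ define
$$
\Phi_t:R_{u,v}\times R_{v,w}\to R_{u,w},\qquad \Phi_t(F',F'')=F'*(F''D_t^{-1}).
$$
By (R3), this is an open embedding and a bijection on positive parts. By Corollary \ref{cor:form},
\begin{equation}\label{eq:product}
\Phi_t^*\,\omega_\M=\varepsilon_v\;\omega_{\M'}\wedge\omega_{\M''}
\end{equation}
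for a sign $\varepsilon_v$. By continuity this sign does not depend on $t$.

We have $\Phi_t(F',F'')D_t=(F'D_t)*F''$. Consider the matrices
$$
G_t=\pi(\Phi_t(F',F''))^I,\qquad H_t=\pi(\Phi_t(F',F'')D_t)^I .
$$
The affine spaces $X_v$ and $X^v$ are contracted linearly to $v$ by $D_t$ and $D_t^{-1}$ respectively. So $G_t$ and $H_t$ are holomorphic in $(1/t,F',F'')$, including at $t=\infty$. Writing $C'=\pi(F')$ and $C''=\pi(F'')$, we have
\begin{equation}\label{eq:GH}
G_\infty=(C')^I,\qquad H_\infty=(C'')^I,\qquad G_tD_t={\rm diag}(t^i\mid i\in I)\,H_t .
\end{equation}

Let $y',y''$ be $2\times n$ matrices, and put $y_t=\binom{y'}{y''D_t}$. The first two columns of $G_ty_t^T$ are $G_t(y')^T$, and the last two are ${\rm diag}(t^i)\,H_t(y'')^T$. Since $2$-forms commute, \eqref{eq:product} and \eqref{eq:GH} give
\begin{equation}\label{eq:limit}
\lim_{t\to\infty}t^{-2\sigma}\,\Jac^I_\M\bigl(\pi(\Phi_t(F',F'')),y_t\bigr)
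=\varepsilon_v\,\Jac^I_{\M'}(C',y')\,\Jac^I_{\M''}(C'',y''),
\end{equation}
locally uniformly for $C'$ and $C''$ in their charts.

\begin{lemma}\label{lem:sign}
If $\M$ is coherent, then $\varepsilon_v=1$ for every splitting $v$.
\end{lemma}

\begin{proof}
The function $\Jac^I_{\M'}(C',y')$ is not identically zero, because $\Pi_{\M'}$ meets a generic $z^\perp$ transversally. It depends only on the columns of $y'$ outside $I$. So it is nonzero for some $C'\in(\Pi_{\M'})_{>0}$ and some $I$-positive $y'$, and then it is positive by Proposition \ref{prop:kappa}(3). Choose $C''$ and $y''$ in the same way.

For large $t$ the matrix $y_t$ is $I$-positive. Indeed, after the sign change, its minor on columns $j_1<j_2<j_3<j_4$ has leading term $t^{j_3+j_4}$ times a product of two positive $2\times2$ minors. Moreover $\pi(\Phi_t(F',F''))$ lies in $(\Pi_\M)_{>0}$. By coherence, the left side of \eqref{eq:limit} is nonnegative. The right side is $\varepsilon_v$ times a positive number.
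\end{proof}

\subsection{Breaking the solutions}

Let $z',z''$ be generic $2\times n$ matrices, and set
$$
z_t=\binom{z'}{z''D_t},\qquad P_t(C)=\kappa(C,z')\,\kappa(CD_t,z'').
$$
Then $P_t$ has degree four in the Pl\"ucker coordinates. The matrix $z_t$ is generic for all but finitely many $t$.

\begin{proposition}\label{prop:break}
For large $t$, the points of $\Pi_\M\cap z_t^\perp$ are in bijection with the splittings of $\M$, and
$$
\lim_{t\to\infty}L^{z_t}_\M(P_t)=\sum_v\varepsilon_v .
$$
\end{proposition}

\begin{proof}
Let $v$ be a splitting. In the coordinates $(F',F'')$, the equations of $z_t^\perp$ are
$$
G_t(z')^T=0,\qquad H_t(z'')^T=0.
$$
At $t=\infty$ they have exactly one solution, by Proposition \ref{prop:kappa}(1). This solution is nondegenerate and lies in the product of the charts. By the implicit function theorem, it extends to a locally unique solution for large $t$.

By \eqref{eq:GH}, at this solution $P_t(G_t)=t^{2\sigma}\kappa(G_t,z')\kappa(H_t,z'')$. So \eqref{eq:limit} and Proposition \ref{prop:kappa}(2) show that its contribution to $L^{z_t}_\M(P_t)$ tends to $\varepsilon_v$. As a flag, the solution converges to a point of $X_v$. Hence different splittings give different solutions.

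It remains to show that there are no others. All solutions lie in $\Pio_\M=R_{u,w}$, since $z_t$ is generic. Let $F_t\in R_{u,w}$ be solutions along a sequence $t\to\infty$. Passing to a subsequence, we may assume that
$$
F_t\to F'\in R_{u',v'},\qquad F_tD_t\to F''\in R_{v'',w''},
$$
where $u\leq u'$ and $w''\leq w$.

We claim that $v'\leq v''$. Since $F'\in U_{v'}$, for large $t$ we can use (R2) to write $F_t=E_tg_t$, with $E_t\in X^{v'}$ and $g_t$ a convergent sequence of lower unitriangular matrices. Then
$$
F_tD_t=(E_tD_t)(D_t^{-1}g_tD_t),
$$
and the second factor tends to the identity. So $F''$ lies in the closure of $X^{v'}$, which proves the claim.

Now $\pi(F')\in(z')^\perp$ and $\pi(F'')\in(z'')^\perp$. By genericity, both $\pi(R_{u',v'})$ and $\pi(R_{v'',w''})$ have dimension at least $2k$. Therefore
$$
4k=\ell(w)-\ell(u)\geq\bigl(\ell(v')-\ell(u')\bigr)+\bigl(\ell(w'')-\ell(v'')\bigr)\geq4k .
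$$
Equality forces $u'=u$, $w''=w$ and $v'=v''=:v$, and it forces $\pi$ to preserve the dimension of both pieces. By (R1) and the genericity of $z'$ and $z''$, the permutation $v$ is a splitting.

Finally, write $F_t=\Phi_t(F'_t,F''_t)$. Both $F'$ and $F''$ lie in $U_v$. Comparing components under (R3) in the limits $F_t\to F'$ and $F_tD_t\to F''$, we get $F'_t\to F'$ and $F''_t\to F''$. By local uniqueness, $F_t$ is eventually the solution constructed from $v$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:valuation}}

\begin{proof}[Proof of Theorem \ref{thm:valuation}]
A tile $\M$ is coherent by Lemma \ref{lem:tile}, so all its signs $\varepsilon_v$ equal $1$ by Lemma \ref{lem:sign}. By Lemma \ref{lem:trace} and Proposition \ref{prop:break}, it has $\deg(\M)$ splittings, and
$$
\deg(\M)=\lim_{t\to\infty}L^{z_t}_\M(P_t).
$$
The polynomial $P_t$ does not depend on $\M$. By Proposition \ref{prop:additive}, we have $\sum a_\M L^{z_t}_\M(P_t)=0$ for all large $t$. Now take the limit.
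\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tau$ and $\tau'$ be tilings, and fix a positive $Z$. Choose $U$ as in the proof of Proposition \ref{prop:additive}. Each tile covers some components of $U(\R)$ and misses the others.

A component covered by $\tau$ is an open subset of $\mathcal A(Z)$. By density it meets a tile of $\tau'$, and so is covered by $\tau'$. The same holds with $\tau$ and $\tau'$ exchanged, and by disjointness no component is covered twice by one tiling. Thus Theorem \ref{thm:valuation} applies to the difference of the two tilings, and
$$
\sum_{\M\in\tau}\deg(\M)=\sum_{\M\in\tau'}\deg(\M).
$$

Take for $\tau'$ the standard BCFW cells, of which there are $\frac1{k+1}\binom{n-4}{k}\binom{n-3}{k}$ \cite{KWZ}. Even-Zohar, Lakrec and Tessler \cite{ELT} proved that these form a tiling. They also inverted the amplituhedron map on each of them by rational functions; see also \cite{ELPSTW}. So each has degree one, and the formula follows.

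The same number counts semistandard tableaux of shape $2^k$ with entries in $[n-4]$. By \cite[\S3]{Lam}, it is therefore the number of Temperley-Lieb immanants of $\Gr(k,n-4)$. The last statement of the theorem holds because every tile has degree at least one.
\end{proof}

\begin{remark}\label{rem:six}
Section \ref{sec:residues} applies to every even $m$. What is special to $m=4$ is Lemma \ref{lem:sign}. There the two triangle positroids share the single vertex $I$, and the matrices $Z_{I,y}$ detect both of them at once. For $m=6$ a cell would break into three pieces with two intermediate vertices, and we do not know how to control the resulting signs.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABL} N. Arkani-Hamed, Y. Bai and T. Lam, \emph{Positive geometries and canonical forms}, JHEP 11 (2017), 039.

\bibitem{ABCGPT} N. Arkani-Hamed, J. Bourjaily, F. Cachazo, A. Goncharov, A. Postnikov and J. Trnka, \emph{Grassmannian geometry of scattering amplitudes}, Cambridge University Press, 2016.

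\bibitem{AT} N. Arkani-Hamed and J. Trnka, \emph{The amplituhedron}, JHEP 10 (2014), 030.

\bibitem{BH} H. Bao and X. He, \emph{Product structure and regularity theorem for totally nonnegative flag varieties}, Invent. Math. 237 (2024).

\bibitem{BD} F. Brown and C. Dupont, \emph{Positive geometries and canonical forms via mixed Hodge theory}, arXiv:2501.03202.

\bibitem{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{ELPSTW} C. Even-Zohar, T. Lakrec, M. Parisi, M. Sherman-Bennett, R. Tessler and L. Williams, \emph{Cluster algebras and tilings for the $m=4$ amplituhedron}, arXiv:2310.17727.

\bibitem{ELT} C. Even-Zohar, T. Lakrec and R. Tessler, \emph{The amplituhedron BCFW triangulation}, Invent. Math. 239 (2025).

\bibitem{Gal} P. Galashin, \emph{Amplituhedra and origami}, arXiv:2410.09574.

\bibitem{GKL} P. Galashin, S. Karp and T. Lam, \emph{Regularity theorem for totally nonnegative flag varieties}, J. Amer. Math. Soc. 35 (2022).

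\bibitem{GL} P. Galashin and T. Lam, \emph{Parity duality for the amplituhedron}, Compos. Math. 156 (2020).

\bibitem{KWZ} S. Karp, L. Williams and Y. Zhang, \emph{Decompositions of amplituhedra}, Ann. Inst. Henri Poincar\'e D 7 (2020).

\bibitem{KL} D. Kazhdan and G. Lusztig, \emph{Representations of Coxeter groups and Hecke algebras}, Invent. Math. 53 (1979), 165--184.

\bibitem{Kle} S. Kleiman, \emph{The transversality of a general translate}, Compos. Math. 28 (1974), 287--297.

\bibitem{KLS} A. Knutson, T. Lam and D. Speyer, \emph{Positroid varieties: juggling and geometry}, Compos. Math. 149 (2013).

\bibitem{KLS2} A. Knutson, T. Lam and D. Speyer, \emph{Projections of Richardson varieties}, J. Reine Angew. Math. 687 (2014).

\bibitem{KWY} A. Knutson, A. Woo and A. Yong, \emph{Singularities of Richardson varieties}, Math. Res. Lett. 20 (2013).

\bibitem{KT} S. T. Krovi and R. Tessler, \emph{The Lagrangian amplituhedron}, arXiv:2608.28561.

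\bibitem{Lam} T. Lam, \emph{Dimers, webs, and positroids}, J. Lond. Math. Soc. 92 (2015).

\bibitem{LamAmp} T. Lam, \emph{Amplituhedron cells and Stanley symmetric functions}, Comm. Math. Phys. 343 (2016).

\bibitem{LamCDM} T. Lam, \emph{Totally nonnegative Grassmannian and Grassmann polytopes}, Current Developments in Mathematics 2014, International Press, 2016.

\bibitem{LPSV} T. {\L}ukowski, M. Parisi, M. Spradlin and A. Volovich, \emph{Cluster adjacency for $m=2$ Yangian invariants}, JHEP 10 (2019), 158.

\bibitem{MS} G. Muller and D. Speyer, \emph{The twist for positroid varieties}, Proc. Lond. Math. Soc. 115 (2017).

\bibitem{OT} S. Oppermann and H. Thomas, \emph{Higher-dimensional cluster combinatorics and representation theory}, J. Eur. Math. Soc. 14 (2012).

\bibitem{PSTW} M. Parisi, M. Sherman-Bennett, R. Tessler and L. Williams, \emph{The magic number conjecture for the $m=2$ amplituhedron and Parke--Taylor identities}, arXiv:2404.03026.

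\bibitem{PSW} M. Parisi, M. Sherman-Bennett and L. Williams, \emph{The $m=2$ amplituhedron and the hypersimplex: signs, clusters, tilings, Eulerian numbers}, Comm. Amer. Math. Soc. 3 (2023).

\bibitem{Pos} A. Postnikov, \emph{Total positivity, Grassmannians, and networks}, arXiv:math/0609764.

\bibitem{Rie} K. Rietsch, \emph{An algebraic cell decomposition of the nonnegative part of a flag variety}, J. Algebra 213 (1999).

\bibitem{Spe} D. Speyer, \emph{Variations on a theme of Kasteleyn, with application to the totally nonnegative Grassmannian}, Electron. J. Combin. 23 (2016).

\bibitem{Tho} T. Thomas, \emph{The Maslov index as a quadratic space}, Math. Res. Lett. 13 (2006).

\end{thebibliography}

\end{document}
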